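\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\hq}{/\!\!/}
\newcommand{\BG}{\overline{B\Gamma}}
\newcommand{\DD}{\mathcal{D}}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{thm}[remark]{Theorem}
\newtheorem{corollary}[remark]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[remark]{Definition}
\newtheorem{example}[remark]{Example}
\newtheorem{conjecture}[remark]{Conjecture}
\newtheorem{question}[remark]{Question}

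\title[Discrete Godbillon--Vey classes from a state sum]{Discrete Godbillon--Vey classes in every codimension from a state sum on triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a piecewise linear analog of the Godbillon--Vey class in every codimension $n$, answering a question from the problem list of Nariman and Yazdi. The local input is a pair of state sums on triangulated cones, made of logarithms of volumes of faces. Their product, summed over the vertices of a triangulation, is a real $2n$-cocycle on the group of compactly supported PL homeomorphisms of $\RR^n$. It gives a characteristic class of PL foliations of degree $3n$, which takes every real value on foliations of the torus $\TT^{3n}$.

For $n>1$ this degree exceeds the classical degree $2n+1$. In codimension two we prove that the shift is forced. The classifying space of framed PL Haefliger structures, known to be $4$-connected, is $5$-connected, and its sixth homotopy group surjects onto $\RR$.

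We conjecture that $3n$ is the first degree of continuous variation for every $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Secondary characteristic classes of foliations are made of derivatives. The basic one, the Godbillon--Vey class of a smooth foliation of codimension $n$, has degree $2n+1$. On a group of diffeomorphisms it is represented by the Bott--Thurston cocycle $\int u_0\,du_1\cdots du_n$, where the $u_i$ are logarithms of Jacobians \cite{Bott}. For piecewise linear (PL) maps the $u_i$ are step functions, and the integral has no meaning.

For $n=1$ one can replace the integral by a sum over break points. This gives the \emph{discrete Godbillon--Vey class} \cite{Ghys,GS}. Whether an analog exists in higher dimensions is Question 9.9 of \cite{NY}. The closest result that we know concerns the classifying space $\BG_n$ of PL Haefliger structures of codimension $n$ with trivialized normal bundle. Using a model of Greenberg \cite{Gr2}, Nariman \cite{N1} proved that $\BG_2$ is $4$-connected. This stops just short of the classical degree $5$.

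We approach the question by a state sum, loosely in the spirit of the one that Beck, Losev and Mnev \cite{BLM} use for two-dimensional field theory. They treat triangulations as vertices of a complex, attach tensors to the cells of each triangulation, and assemble the tensors into a closed cochain on that complex. We too build a closed cochain from local data. Our complex $\Xi$ remembers how a triangulation sits in space:
\begin{itemize}
\item A $k$-cell of $\Xi$ is a triangulated cone with $k+1$ realizations as a fan in $\RR^n$.
\item Its faces are obtained by forgetting one realization.
\item Cells related by subdivision are identified. Hence a state sum on $\Xi$ must be strictly invariant under Pachner moves.
\end{itemize}
Thus $\Xi$ is the classifying space of the group of germs of PL homeomorphisms at a point. The construction has two steps.

\textbf{Step 1 (at one vertex).} To each face of a fan we attach the logarithm of its volume distortion, a function of the realization. Exterior products of these functions, summed over flags of faces, give two closed $n$-cochains $\alpha,\beta$ on $\Xi$.

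\textbf{Step 2 (over all vertices).} For a tuple of PL homeomorphisms, the cup product $\alpha\cup\beta$ of their germs vanishes away from the vertices of a triangulation. We set
\begin{equation}\label{intro gv}
\gv=\sum_{x\in\RR^n}(\alpha\cup\beta)(\text{germs at }x).
\end{equation}

The table compares this with the smooth theory.

\medskip
\begin{center}
\begin{tabular}{c|c}
\textbf{PL} & \textbf{Smooth}\\ \hline\hline
log volumes of faces of all dimensions & log Jacobian\\ \hline
sum over vertices & integral over the fiber\\ \hline
invariance under subdivision & change of variables\\ \hline
group cocycle of degree $2n$ & group cocycle of degree $n+1$\\ \hline
class of foliations of degree $3n$ & class of foliations of degree $2n+1$
\end{tabular}
\end{center}

\subsection{Main results}
\begin{enumerate}[(i)]
\item The state sums $\alpha,\beta$ are closed and independent of the triangulation -- Theorem \ref{thm: local}. As an aside, they give two independent classes of the classical degree $m+1$ on the group of piecewise \emph{projective} homeomorphisms of $S^m$, $m\ge2$ -- Proposition \ref{prop: projective}.
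\item For every $n$, formula (\ref{intro gv}) is a $2n$-cocycle on $\PL_c(\RR^n)$, and it comes from a class $\GV$ of degree $3n$ of PL foliations -- Propositions \ref{prop: gv} and \ref{prop: GV}. For $n=1$ this is the known class.
\item These classes take all real values on explicit cycles -- Theorem \ref{thm: cycle}. In particular $H_{2n}(\PL_c(\RR^n))$ and $H_{3n}(\BG_n)$ surject onto $\RR$, and $\TT^{3n}$ carries a continuum of pairwise non-cobordant PL foliations of codimension $n$ -- Corollary \ref{cor: variation}.
\item The space $\BG_2$ is $5$-connected and $\pi_6(\BG_2)$ surjects onto $\RR$ -- Theorem \ref{thm: codim 2}. So in codimension two there is no class of the classical degree, and ours has the lowest possible degree.
\end{enumerate}
For $n\geq3$ we do not prove that the degree $3n$ is minimal; see Conjecture \ref{conj}.

\section{Warm up: dimension one}\label{sec: warm up}

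Throughout, groups are discrete and maps preserve orientation. Homology has integer coefficients, and $X\hq H$ is the homotopy quotient. A $k$-cochain on a group is a function $\varphi(f_0,\dots,f_k)$ invariant under $f_i\mapsto f_ig$. We write $G_n=\PL_c(\RR^n)$ for the group of compactly supported PL homeomorphisms.

\subsection{Local data}
A germ $f$ of a PL homeomorphism of the line has a right and a left slope. Let $\ell_+(f),\ell_-(f)$ be their logarithms, and put
\begin{equation}\label{n=1}
\alpha(f_0,f_1)=\ell_+(f_1)-\ell_+(f_0),\qquad
\beta(f_0,f_1)=(\ell_+-\ell_-)(f_1)-(\ell_+-\ell_-)(f_0).
\end{equation}
The cocycle $\beta$ vanishes when $f_1f_0^{-1}$ has no break. So the sum (\ref{intro gv}) is finite and defines a $2$-cocycle on $G_1$. After antisymmetrization it is, up to a constant factor, the cocycle of \cite{Ghys,GS}.

\subsection{A cycle}
Take $f_+$ supported in $[0,1]$ and $f_-$ supported in $[-1,0]$, with slopes $e^{\lambda_+}$ and $e^{\lambda_-}$ at $0$. They commute, so they define a $2$-cycle. Only the origin contributes to the value of $\gv$ on it, and the value is $\pm\lambda_+\lambda_-$.

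We will reproduce both features in dimension $n$: a cocycle that sees only vertices, and two commuting families that touch at one point.

\section{State sums on triangulated cones}

\subsection{Local data: logarithms of volumes}
A \emph{fan} will mean a complete simplicial fan in $\RR^n$. Its $n$-cones are \emph{chambers} and its $(n-1)$-cones are \emph{walls}. Let $C_n$ be the group of homeomorphisms of $\RR^n$ that are linear on the cones of some fan. We call them \emph{conical}. A germ $f$ of a PL homeomorphism at a point $x$ determines a conical map $f_x$, by $f_x(y)=f(x+y)-f(x)$ for small $y$. One has $(fg)_x=f_{g(x)}g_x$.

If $f$ is linear on a $j$-dimensional cone $\tau$, let $\ell_\tau(f)$ be the logarithm of the factor by which $f$ multiplies $j$-dimensional volume on $\tau$. When $g$ is linear on $\tau$ and $f$ is linear on $g\tau$,
\begin{equation}\label{chain rule}
\ell_\tau(fg)=\ell_{g\tau}(f)+\ell_\tau(g).
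\end{equation}

For real functions $u_1,\dots,u_n$ of a map, put
\[
(u_1\wedge\dots\wedge u_n)(f_0,\dots,f_n)=\frac1{n!}\det\big(u_i(f_j)-u_i(f_0)\big)_{i,j=1}^n .
\]
This is the signed volume of the simplex with vertices $u(f_j)\in\RR^n$. Hence it satisfies the cocycle identity, it is alternating in the $f_j$, and it does not change if constants are added to the $u_i$. If the $u_i$ are homomorphisms on an abelian group, it represents their cup product.

\subsection{The two state sums}
A \emph{flag} of a fan $\Sigma$ is a chain $F=(\tau_1\subset\dots\subset\tau_n)$ of cones with $\dim\tau_j=j$. Let $v_j$ generate the ray of $\tau_j$ that is not in $\tau_{j-1}$, and let $\epsilon(F)$ be the sign of $\det(v_1,\dots,v_n)$. Let $\bar\tau_n$ be the other chamber containing the wall $\tau_{n-1}$, and let $\bar v_n$ generate its remaining ray.

\begin{definition}
Let $n\geq2$ and $f_0,\dots,f_n\in C_n$. Choose a fan on which all $f_i$ are linear, and evaluate on $(f_0,\dots,f_n)$ the expressions
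\begin{align}
\beta&=\sum_F\epsilon(F)\;\ell_{\tau_1}\wedge\dots\wedge\ell_{\tau_{n-1}}\wedge\ell_{\tau_n},\label{beta}\\
\alpha&=\sum_F\epsilon(F)\;\ell_{\tau_1}\wedge\dots\wedge\ell_{\tau_{n-2}}\wedge\ell_{\tau_n}\wedge\ell_{\bar\tau_n}.\label{alpha}
\end{align}
For $n=1$ we keep (\ref{n=1}), which agrees with (\ref{beta}).
\end{definition}

For $f\in C_n$ consider the linear subspace
\[
V(f)=\{v\mid f(y+sv)=f(y)+sf(v)\text{ for all }y\in\RR^n,\ s\in\RR\}.
\]
Call a tuple $(f_0,\dots,f_k)$ \emph{cylindrical} if $\bigcap_iV(f_if_0^{-1})\neq0$. Every subtuple of a cylindrical tuple is cylindrical.

\subsection{Independence of the triangulation}

\begin{thm}\label{thm: local}
The state sums have the following properties.
\begin{enumerate}[(i)]
\item They do not depend on the fan.
\item They are $n$-cocycles on $C_n$.
\item The cocycle $\beta$ vanishes on cylindrical tuples.
\end{enumerate}
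\end{thm}

\begin{proof}
The case $n=1$ is Section \ref{sec: warm up}, so let $n\ge2$.

(i) Two fans have a common refinement, so it suffices to compare $\Sigma$ with a refinement $\Sigma'$. For $\tau\in\Sigma'$ let $\hat\tau$ be the smallest cone of $\Sigma$ containing $\tau$. The flags of $\Sigma'$ with $\dim\hat\tau_j=j$ for all $j$ correspond bijectively to the flags of $\Sigma$, and corresponding flags contribute equal terms.

For any other flag, let $j$ be the largest index with $\dim\hat\tau_j>j$. Then $j<n$ and $\hat\tau_j=\hat\tau_{j+1}$. So $\tau_j$ separates two $(j+1)$-cones of $\Sigma'$ inside $\hat\tau_{j+1}$. Replace $\tau_{j+1}$ by the other one. Then, for $i=j+2,\dots,n$, replace $\tau_i$ by the unique $i$-cone of $\Sigma'$ in $\hat\tau_i$ that contains the new $\tau_{i-1}$.

This is an involution, and it reverses $\epsilon$. It preserves the cones $\hat\tau_i$ and the linear spans of the $\tau_i$, so it preserves the functions $\ell_{\tau_i}$. It also preserves $\ell_{\bar\tau_n}$. Indeed, $\bar\tau_n$ lies in $\hat\tau_n$ if $j=n-1$, and otherwise it lies in the neighbor of $\hat\tau_n$ across $\hat\tau_{n-1}$. Hence these flags cancel in pairs.

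(ii) By (i) we may use one fan for all faces of an $(n+2)$-tuple, and then each summand satisfies the cocycle identity. For invariance under $f_i\mapsto f_ig$, choose $\Sigma$ on which $g$ and all $f_ig$ are linear. The $f_i$ are linear on the fan $g\Sigma$, and $g$ preserves the signs of flags. By (\ref{chain rule}), the functions attached to corresponding cones differ by constants.

(iii) By (ii) we may assume $f_0=\id$. Take $v\neq0$ in every $V(f_i)$. On a complement of $\RR v$ choose a fan on which all $f_i$ are linear, and take its product with the fan $\{\RR_{\ge0}v,\RR_{\le0}v\}$. Exchanging $v$ and $-v$ reverses the sign of every flag and preserves every $\ell_\tau$. So the sum vanishes.
\end{proof}

\begin{remark}
The cancellation in (i) is the one that makes the signed sum of flags of a polytope a scissors congruence invariant, as in the Hadwiger invariants; see \cite{Dupont}.
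\end{remark}

\subsection{Example: the torus of a fan}
Let $n\geq2$ and fix a fan with a generator $v$ on each ray. The maps that are linear on the fan and send each $v$ to $e^{t_v}v$ form an abelian subgroup of $C_n$. On it $\ell_\tau=\sum_{v\in\tau}t_v$. For a chamber $\sigma$, let $t_\sigma$ be the wedge of the $t_v$, $v\in\sigma$, in a positively oriented order. Then
\begin{equation}\label{torus}
\beta=n!\sum_\sigma t_\sigma,\qquad
\alpha=-2\beta+\sum_F\epsilon(F)\,t_{v_1}\wedge\dots\wedge t_{v_{n-2}}\wedge t_{v_n}\wedge t_{\bar v_n}.
\end{equation}
For the second formula, note that modulo $t_{v_1},\dots,t_{v_{n-2}}$ we have
\[
\ell_{\tau_n}\wedge\ell_{\bar\tau_n}=t_{v_{n-1}}\wedge t_{\bar v_n}+t_{v_n}\wedge t_{v_{n-1}}+t_{v_n}\wedge t_{\bar v_n}.
\]
Each of the first two terms contributes $-\beta$.

\begin{example}[The test fan]\label{ex: test}
Take an iterated barycentric subdivision $\Sigma_0$ of the fan of orthants. Each of its cones of codimension two lies in at least four chambers. Make it so fine that it has chambers $\sigma_1,\sigma_2$, with sets of rays $S_1,S_2$, for which the star of any ray of $S_1$ meets the star of any ray of $S_2$ only at $0$. Let $\Sigma$ be obtained by stellar subdivision of $\sigma_1$ at $z=\sum_{v\in S_1}v$.

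Set $t_v=0$ for $v\notin S_1\cup S_2$. We claim that then
\begin{equation}\label{test}
\beta=n!\,t_{\sigma_2},\qquad \alpha=-n!\,t_{\sigma_1}+c\,t_{\sigma_2}
\end{equation}
for some constant $c$.

All rays in a monomial of (\ref{torus}) lie in the star of one ray, so no monomial mixes $S_1$ and $S_2$. Since $\sigma_1$ is not a chamber of $\Sigma$, the formula for $\beta$ follows.

Now consider a flag with $\{v_1,\dots,v_{n-2},v_n,\bar v_n\}=S_1$. If $v_{n-1}\ne z$, then $\tau_n$ and $\bar\tau_n$ lie outside $\sigma_1$, and $\tau_{n-2}$ lies in only three chambers of $\Sigma_0$. This is impossible, so $v_{n-1}=z$. There are $n!$ such flags. Each contributes $-t_{\sigma_1}$, because
\[
\det(v_1,\dots,v_{n-2},z,v_n)=-\det(v_1,\dots,v_{n-2},v_n,\bar v_n).
\]
\end{example}

\subsection{Aside: piecewise projective homeomorphisms}
Regard $S^m$ as the space of rays in $\RR^{m+1}$. A homeomorphism of $S^m$ is \emph{piecewise projective} if on each chamber of some fan it is induced by a linear map.

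\begin{proposition}\label{prop: projective}
For $m\geq2$, the cocycles $\alpha,\beta$ descend to the group of piecewise projective homeomorphisms of $S^m$. They map its homology in degree $m+1$ onto $\RR^2$.
\end{proposition}

\begin{proof}
Let $n=m+1$. The linear maps on two adjacent chambers are proportional on the common wall. The product of these ratios around a cone of codimension two is $1$, as one sees on a nonzero vector of that cone. Since $S^m$ is simply connected, the linear maps can be rescaled to agree on all walls. So the group is $C_n/\RR_{>0}$.

Rescaling the $f_i$ independently replaces $\ell_\tau$ by $\ell_\tau+(\dim\tau)s$, for one function $s$. So $\alpha$ and $\beta$ change by sums in which one factor is replaced by a multiple of $s$. These sums vanish. If the missing factor is $\ell_{\tau_j}$ in $\beta$, or $\ell_{\tau_j}$ with $j\le n-2$ in $\alpha$, pair the flags that differ only in $\tau_j$. If it is $\ell_{\bar\tau_n}$, pair those that differ only in $\tau_{n-1}$. The case of $\ell_{\tau_n}$ in $\alpha$ reduces to the last one by exchanging $\tau_n$ and $\bar\tau_n$.

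Surjectivity follows from (\ref{test}), by evaluating on $n$-tori that scale the rays of $S_1$ or of $S_2$.
\end{proof}

\section{The discrete Godbillon--Vey class in dimension $n$}

\subsection{The cocycle on the group}

\begin{proposition}\label{prop: gv}
The formula
\[
\gv(f_0,\dots,f_{2n})=\sum_{x\in\RR^n}\alpha(f_{0,x},\dots,f_{n,x})\,\beta(f_{n,x},\dots,f_{2n,x})
\]
defines a real $2n$-cocycle on $G_n$.
\end{proposition}

\begin{proof}
Triangulate $\RR^n$ so that all $f_i$ are affine on the simplices. The tuple of germs at $x$ is cylindrical unless $x$ is a vertex lying in the support of some $f_i$. So the sum is finite by Theorem \ref{thm: local}(iii). Each summand satisfies the cocycle identity. Invariance follows from $(f_ig)_x=f_{i,g(x)}g_x$ and Theorem \ref{thm: local}(ii).
\end{proof}

\subsection{The class of foliations}\label{ss: strata}
Let $\Gamma_n$ be the \'etale groupoid of germs of PL homeomorphisms of $\RR^n$. A transversely oriented PL foliation of codimension $n$ has a classifying map to $B\Gamma_n$ \cite{Haefliger}. The space $\BG_n$ is the homotopy fiber of the map from $B\Gamma_n$ that classifies the oriented normal bundle.

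The space $N_k$ of $k$-simplices of the nerve consists of tuples $p=(x;f_1,\dots,f_k)$ of germs at $x$. It is a non-Hausdorff $n$-manifold. Put
\[
V(p)=\bigcap_iV(f_{i,x}),\qquad N_k^d=\{p\mid\dim V(p)\geq d\}.
\]
The $N^d_\bullet$ are simplicial subspaces. Denote their realizations by
\[
B\Gamma_n=B^0\supset B^1\supset\dots\supset B^n\supset B^{n+1}=\varnothing.
\]

Suppose $\dim V(p)=d$. Extend the germs to the global maps $y\mapsto f_i(x)+f_{i,x}(y-x)$. The germs of these maps form an open subset $U\cong\RR^n$ of $N_k$. On the affine plane $A=x+V(p)$ the space $V$ is constant. At a point $y\notin A$ it is larger, since it also contains $y-x$. We call $A$, together with the extended maps, a \emph{$d$-stratum}. In particular $N_k^d$ is open.

The sets $U$ and $N_k^{d+1}$ cover $N_k^d$, and two different sets $U$ meet only inside $N_k^{d+1}$. Using singular chains subordinate to this cover, we get
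\[
H_*(N_k^d,N_k^{d+1})=\bigoplus_{d\text{-strata}}H_*(\RR^n,\RR^n\setminus A),
\]
which is concentrated in degree $n-d$. Therefore
\begin{equation}\label{strata}
H_{j+n-d}(B^d,B^{d+1})=H_j(Q^d).
\end{equation}
Here $Q^d$ is the chain complex generated by cooriented $d$-strata. Its differential is the usual one, except that a face with larger $V$ counts as zero.

For $d=0$, the complex $Q^0$ consists of tuples of germs at a point, modulo cylindrical ones. So $\alpha\cup\beta$ is a cocycle on $Q^0$.

\begin{definition}
The \emph{discrete Godbillon--Vey class} $\GV\in H^{3n}(B\Gamma_n;\RR)$ is the image of the class of $\alpha\cup\beta$ in $H^{3n}(B^0,B^1;\RR)$.
\end{definition}

\begin{proposition}\label{prop: GV}
Let $X$ be a closed oriented $2n$-manifold and $\pi_1X\to G_n$ a homomorphism. Let $M$ be a closed oriented PL $n$-manifold, on which $\pi_1X$ acts through an embedded $\RR^n$. Then the foliated $M$-bundle $W\to X$ satisfies $\langle\GV,[W]\rangle=\pm\langle\gv,[X]\rangle$, with a sign depending only on $n$.
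\end{proposition}

\begin{proof}
The image $H$ of $\pi_1X$ is supported in a ball $D$. Outside $D$ the foliation is a product, and its classifying map factors through the $n$-manifold $M$. Since $3n>n+1$, we may compute relative to $M$ and excise this part. So the class of $W$ is the image of $[X]\times[D,\partial D]$ under
\[
(D\hq H,\partial D\hq H)\longrightarrow(B\Gamma_n,\RR^n),
\]
where $\RR^n=N_0$ is contractible. The class $[D,\partial D]$ restricts to the local orientation at every interior point. Hence, under (\ref{strata}), a tuple of elements of $H$ goes to the sum over $x$ of its tuples of germs at $x$. The value of $\alpha\cup\beta$ on this sum is $\gv$.
\end{proof}

\subsection{A cycle: two tori touching at a point}

\begin{thm}\label{thm: cycle}
For all $\lambda_1,\dots,\lambda_{2n}\in\RR$ there is a homomorphism $\ZZ^{2n}\to G_n$ with
\[
\langle\gv,[\TT^{2n}]\rangle=\pm(n!)^2\,\lambda_1\cdots\lambda_{2n}.
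\]
\end{thm}

\begin{proof}
For $n=1$ see Section \ref{sec: warm up}. For $n\geq2$ take the fan $\Sigma$ of Example \ref{ex: test}, and index the $\lambda$'s by $S_1\cup S_2$. We first extend the torus action to an action with compact support.

Write a point as $x=\sum_vx_vv$, where $x_v\geq0$ and the rays with $x_v>0$ span a cone. For $\sum_vx_v\leq n+1$, define $h=h(x)\geq0$ by
\[
h+\frac1{n+1}\sum_v\max(x_v-h,0)=1 .
\]
At most $n$ of the $x_v$ are nonzero, so the left side is strictly increasing in $h\ge0$. Hence $h$ is a well defined PL function. It equals $1$ near the origin and $0$ where $\sum x_v=n+1$. Extend it by zero.

For $v\in S_1\cup S_2$, choose a PL homeomorphism $\theta_v$ of $[0,1]$ with slope $e^{\lambda_v}$ at $0$. Define $g_v$ by
\[
x_v\longmapsto h\,\theta_v(x_v/h)\qquad\text{if }0<x_v<h,
\]
with all other coordinates, and all other points, unchanged. This map is PL. It does not change any of the numbers $\max(x_w-h,0)$, so it preserves $h$. It follows that $g_v\in G_n$ and that the $g_v$ commute. Moreover $g_v$ preserves every cone, is supported in the star of $v$, and has at $0$ the germ that scales $v$ by $e^{\lambda_v}$.

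The class $[\TT^{2n}]$ is represented by
\[
\sum_{\pi}\mathrm{sign}(\pi)\,(\id,\ g_{\pi(1)},\ g_{\pi(2)}g_{\pi(1)},\ \dots),
\]
the sum over all orderings $\pi$ of the generators. Let $x\neq0$. The open cone containing $x$ is invariant, and it misses all stars of $S_1$ or all stars of $S_2$. So some $g_v$ is the identity near that cone. Then each tuple in the sum has two consecutive entries with the same germ at $x$, and $\alpha\cup\beta$ vanishes on it.

Only the origin remains. By (\ref{test}), the class of $\alpha\cup\beta$ there is $-(n!)^2\,t_{\sigma_1}\wedge t_{\sigma_2}$, which gives the stated value.
\end{proof}

\begin{corollary}\label{cor: variation}
Let $n\geq1$.
\begin{enumerate}[(i)]
\item $H_{2n}(G_n)$ surjects onto $\RR$. So does $H_{2n}$ of the group of PL homeomorphisms of any closed oriented PL $n$-manifold.
\item For every $r\in\RR$, the torus $\TT^{3n}$ has a PL foliation of codimension $n$ with trivial normal bundle and $\langle\GV,[\TT^{3n}]\rangle=r$. Different values of $r$ give foliations that are not oriented cobordant.
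\item $\GV$ maps $H_{3n}(\BG_n)$ onto $\RR$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem \ref{thm: cycle} and Proposition \ref{prop: GV}. For (ii) take $M=\TT^n$. By the Alexander trick, a bundle whose holonomy is supported in a ball is trivial as a PL bundle. So $W\cong\TT^{3n}$, and the normal bundle, which is the vertical tangent bundle, is trivial. Characteristic numbers are cobordism invariants. Part (iii) follows from (ii).
\end{proof}

\begin{remark}
Part (ii) is a PL counterpart, in every codimension, of Thurston's continuous variation of the smooth class \cite{Thurston}.
\end{remark}

\section{Codimension two: the degree is optimal}

Our aim is to show that $\BG_2$ has no homology in degree $5$. We first separate the contribution of a vertex from that of the directions around it. We then show that the two cancel in low degrees.

\subsection{From affine germs to conical germs}
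In this subsection $n$ is arbitrary. Let $\Gamma^\lin\subset\Gamma_n$ be the open subgroupoid of germs of conical maps, at all points of $\RR^n$. Let $Y$ be the classifying space of its restriction to $\RR^n\setminus0$.

\begin{proposition}\label{prop: pushout}
Both maps
\[
B\Gamma^\lin\to B\Gamma_n,\qquad\big(\RR^n\hq C_n,\ (\RR^n\setminus0)\hq C_n\big)\to(B\Gamma^\lin,Y)
\]
are homology isomorphisms.
\end{proposition}

\begin{proof}
For the second map, the $k$-simplices based at the origin are indexed by $C_n^k$ on both sides. By the covering argument of Section \ref{ss: strata}, each contributes one copy of $H_*(\RR^n,\RR^n\setminus0)$ on both sides.

For the first map, we compare the filtrations by $\dim V$. If $p$ is a tuple of germs of conical maps at $x$, then $x\in V(p)$. So its stratum is the linear subspace $V(p)$, and the extended maps fix $0$. Thus (\ref{strata}) holds for $\Gamma^\lin$, with $Q^d$ replaced by the subcomplex $Q^d_\lin$ spanned by strata of this kind. It suffices to show that $Q^d_\lin\to Q^d$ is a homology isomorphism.

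Fix a $d$-dimensional subspace $V$. Put
\[
P=\{f\in C_n\mid V\subset V(f),\ fV=V\},\qquad P'=V\rtimes P,
\]
where $V$ acts by translations. Let $Z\subset BP$ be the subcomplex of tuples with $\bigcap_iV(f_i)\neq V$, and let $Z'\subset BP'$ be its preimage. Identify every affine $d$-plane with $V$ by an affine map, which we take to be linear for linear planes. The resulting equivalences of groupoids, and their homotopies, use only affine maps. So they preserve these subcomplexes and give
\[
H_*(Q^d_\lin)=H_*(BP,Z;\mathfrak o),\qquad H_*(Q^d)=H_*(BP',Z';\mathfrak o),
\]
where $\mathfrak o$ is the coorientation character.

The spectral sequence of $BP'\to BP$ has
\[
E^2_{p,q}=H_p\big(BP,Z;\textstyle\bigwedge^q_{\ZZ}V\otimes\mathfrak o\big).
\]
The scalar $2$ is central in $P$, so it acts trivially on this group. Here the standard homotopy preserves $Z$, because scalars are linear. On the other hand it acts on the coefficients by $2^q$. For $q>0$ the coefficients form a $\QQ$-vector space, so $E^2_{p,q}=0$. Only the row $q=0$ remains.
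\end{proof}

\begin{remark}
For $n=1$ this recovers, in homology, Greenberg's description of $\BG_1$ as a join $B\RR*B\RR$ \cite{Gr1}. For $n=2$ it is a variant of his model \cite{Gr2}. The last step of the proof is the ``center kills'' argument \cite{Dupont}.
\end{remark}

\subsection{Cutting the circle of directions}
From now on $n=2$ and $C=C_2$. Let $S^1$ be the circle of rays, and let $\Lambda$ be the \'etale groupoid over $S^1$ of germs of conical maps along rays. Radial projection has contractible fibers on each space of the nerve, so $Y\simeq B\Lambda$. Put $E=S^1\hq C$, and let $e\colon E\to Y$ be the map that takes germs.

For an open arc $U$ whose closure is not the whole circle, let $C(U)\subset C$ be the subgroup of maps that are the identity near all rays outside $U$. We use two elementary facts.
\begin{enumerate}[(a)]
\item Any two closed sectors are conically homeomorphic, with prescribed germs along the boundary rays. To see this, cut both into the same number of convex sectors and match the rays.
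\item If $U\subset U'$, then $C(U)\to C(U')$ is a homology isomorphism. Indeed, by (a), a finite subset of $C(U')$ can be conjugated into $C(U)$ by an element of $C(U')$ that is the identity on a given compact arc in $U$. Conjugation acts trivially on homology.
\end{enumerate}

We also use two standard results. For an \'etale groupoid $\mathcal G$ over a $1$-manifold, let $\DD(\mathcal G)$ be the following category. Its objects are compact arcs $J$. A morphism $J\to J'$ is the germ along $J$ of a section of the source map that carries $J$ into $J'$.
\begin{itemize}
\item There is a natural weak equivalence $B\DD(\mathcal G)\simeq B\mathcal G$ (Segal \cite{Segal}).\footnote{This is usually stated with open sets, and the proof for compact arcs is the same. The category of pairs $(J,x)$ with $x\in\operatorname{int}J$ maps to both sides. The fibers on one side are open arcs. On the other side they are the categories of arcs around a point, which are cofiltered.}
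\item If a functor $X$ from a category $\DD$ to spaces sends all morphisms to homology isomorphisms, then $X(J)$ maps by a homology isomorphism to the homotopy fiber of $\operatorname{hocolim}X\to B\DD$ over $J$ (the homological form of Quillen's Theorem B; see \cite{MS}).
\end{itemize}

\begin{lemma}\label{lem: fibration}
Let $(W,H)$ be $(S^1,C)$ or $(U,C(U))$. Let $J\subset W$ be a compact arc, and let $H_J$ be the subgroup of maps that are the identity near $J$. Then $BH_J$ maps by a homology isomorphism to the homotopy fiber of $W\hq H\to Y$.
\end{lemma}

\begin{proof}
For $I\in\DD(\Lambda)$, let $\Emb(I,W)$ be the set of germs along $I$ of conical embeddings into $W$. Put $X(I)=\Emb(I,W)\hq H$, a contravariant functor of $I$. By (a) the action of $H$ is transitive. So $X(I)$ is the classifying space of a stabilizer, which is the product of the groups $C(U')$ over the one or two complementary arcs $U'$. By (b), $X$ sends morphisms to homology isomorphisms.

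The Grothendieck construction of $X$ is equivalent to $\DD(H\ltimes W)$, by sending an embedding to its image. This equivalence is compatible with the functors to $\DD(\Lambda)$. The two results above now give the claim.
\end{proof}

The group $C(U)$ has trivial germs at the ends of the closed arc $\overline U$. So the map $\overline U\times BC(U)\simeq\overline U\hq C(U)\to Y$ is constant on each end. Its adjoint is a map
\[
\omega_U\colon BC(U)\to\Omega Y.
\]

\begin{lemma}\label{lem: scanning}
The map $\omega_U$ is a homology isomorphism. In particular, $Y$ is simply connected.
\end{lemma}

\begin{proof}
Choose a larger arc $W=U\cup J\cup U'$, where $J$ is a compact arc separating $U$ from $U'$. Slide the point at which germs are taken from $J$, across $U$, to the end of $W$. This is a null-homotopy of $W\hq C(W)\to Y$. It identifies the homotopy fiber with $BC(W)\times\Omega Y$.

Since $C(U')$ acts trivially on $U\cup J$, the homology isomorphism of Lemma \ref{lem: fibration} becomes, up to reversal of loops, the composite
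\[
BC(U)\times BC(U')\xrightarrow{(\mu,\,\mathrm{pr}_1)}BC(W)\times BC(U)\xrightarrow{\id\times\omega_U}BC(W)\times\Omega Y.
\]
Here $\mu$ is induced by the inclusion of groups. The first arrow is a map of trivial bundles over $BC(U)$, and by (b) it is a homology isomorphism on fibers. So it is a homology isomorphism. Hence so are $\id\times\omega_U$ and its retract $\omega_U$. In particular $\Omega Y$ is connected, and $Y$ is connected since $S^1$ is.
\end{proof}

\begin{remark}
These two lemmas are a form of the one-dimensional Mather--Thurston theorem for the groupoid $\Lambda$. The method is that of \cite{Segal,Gr1}.
\end{remark}

\subsection{The space of directions is $2$-connected}

\begin{lemma}\label{lem: Y}
$H_2(Y)=0$. Hence $Y$ is $2$-connected.
\end{lemma}

\begin{proof}
Let $\widetilde\GL$ be the universal covering group of $\GL_2^+(\RR)$. The linear germs give a subspace
\[
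Y_0=S^1\hq\GL_2^+(\RR)\simeq B\widetilde\GL
\]
of $Y$. Let $L$ be the group of upper triangular matrices with positive diagonal, that is, of linear germs along the first ray. Let $K$ be the group of all conical germs along that ray. It consists of the pairs $(f_-,f_+)\in L\times L$ that agree on the ray, and $L\subset K$ is the diagonal.

As in (\ref{strata}), we have $H_{j+1}(Y,Y_0)=H_j(K,L)$. The boundary map to $H_j(\widetilde\GL)$ is the difference of the maps induced by $f_+$ and $f_-$. So there is an exact sequence
\[
H_2(K,L)\to H_2(\widetilde\GL)\to H_2(Y)\to H_1(K,L)\to H_1(\widetilde\GL).
\]
The group $H_1(K,L)$ is identified with $\RR$ by $\log\det f_+-\log\det f_-$, so the last map is injective. It remains to show that the first map is onto.

\emph{The group $H_2(\widetilde\GL)$ is generated by the diagonal subgroup.} Let $\Delta\cong\RR^2$ be the group of positive diagonal matrices. By the center kills argument, applied to $\mathrm{diag}(2,1)$, we have $H_*(L)=H_*(\Delta)$.

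Let $\widetilde\GL$ act on the universal cover $\RR$ of $S^1$, and on the simplicial complex of chains $x_0<\dots<x_p<x_0+\pi$. This complex is contractible: a finite set of vertices with consecutive gaps less than $\pi$ spans a subcomplex that collapses from left to right. The action is transitive on $p$-simplices for $p=0,1,2$. The stabilizers are $L$, $\Delta$ and the positive scalars.

In the equivariant spectral sequence, $d^1\colon E^1_{2,0}\to E^1_{1,0}$ is the identity of $\ZZ$. So $E^2_{2,0}=0$. The differential $E^1_{1,1}\to E^1_{0,1}$ is, up to sign, $(s,t)\mapsto(t-s,s-t)$ on $\RR^2$. Its kernel consists of the scalars, and these are the image of $E^1_{2,1}$. So $E^2_{1,1}=0$, and $H_2(\Delta)\to H_2(\widetilde\GL)$ is onto.

\emph{The diagonal classes are boundaries.} The group $H_2(\Delta)=\bigwedge^2_\ZZ\Delta$ is generated by the classes $a\wedge a'$, $a\wedge d$ and $d\wedge d'$. Here $a,a'$ have the form $\mathrm{diag}(*,1)$ and $d,d'$ have the form $\mathrm{diag}(1,*)$. The commuting pairs $(a,a),(1,d)$ and $(1,d),(1,d')$ in $K$ have boundaries $a\wedge d$ and $d\wedge d'$. A quarter turn conjugates $a\wedge a'$ to a class of the form $d\wedge d'$.

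Thus $H_2(Y)=0$. By Lemma \ref{lem: scanning} and the Hurewicz theorem, $Y$ is $2$-connected.
\end{proof}

\subsection{The connectivity theorem}
The projection $E\to BC$ is an oriented circle bundle, and we regard it as a principal one. Let $\rho\colon H_j(E)\to H_{j+1}(E)$ be given by the action of the class $[S^1]$.

\begin{lemma}\label{lem: cancel}
The map
\[
(e_*\rho,\ e_*)\colon H_j(E)\to H_{j+1}(Y)\oplus H_j(Y)
\]
is bijective for $0\le j\leq3$ and surjective for $j=4$.
\end{lemma}

\begin{proof}
The case $j=0$ is clear. Let $U=S^1\setminus J$, and let $i\colon BC(U)\to E$ be given by a ray in $J$. By Lemmas \ref{lem: scanning} and \ref{lem: Y}, the group $C(U)$ has the homology of the simply connected space $\Omega Y$. So Lemma \ref{lem: fibration} gives the Serre exact sequence
\[
H_4(C(U))\xrightarrow{i_*}H_4(E)\xrightarrow{e_*}H_4(Y)\to H_3(C(U))\xrightarrow{i_*}H_3(E)\xrightarrow{e_*}\cdots.
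\]

For a class $z$ of positive degree, $\rho i_*z$ is the image of $[S^1]\times z$ under $S^1\hq C(U)\to E$. The group $C(U)$ acts trivially near $J$. Hence $e_*\rho i_*$ is, up to sign, $(\omega_U)_*$ followed by the homology suspension $H_j(\Omega Y)\to H_{j+1}(Y)$. Since $Y$ is $2$-connected, the map $\Sigma\Omega Y\to Y$ is $5$-connected. So $e_*\rho i_*$ is bijective for $1\le j\leq3$ and surjective for $j=4$.

In particular $i_*$ is injective for $j\leq3$. By exactness, $e_*$ is surjective for $j\leq4$, with kernel the image of $i_*$. The claim follows.
\end{proof}

\begin{thm}\label{thm: codim 2}
The space $\BG_2$ is $5$-connected, and $\GV$ maps $\pi_6(\BG_2)$ onto $\RR$.
\end{thm}

\begin{proof}
Oriented PL plane bundles are classified by their Euler class. So $\BG_2$ is the circle bundle over $B\Gamma_2$ associated with the normal bundle. Let $\Phi$ be its restriction to $B\Gamma^\lin$. Homology isomorphisms remain so after pulling back an oriented circle bundle, by the Gysin sequence. So by Proposition \ref{prop: pushout}, $\Phi$ has the homology of $\BG_2$.

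Over $Y$ the bundle $\Phi$ is $S^1\times Y$, since $Y$ is $2$-connected. Over $\RR^2\hq C\simeq BC$ it is the bundle $E$ itself. The pair $(\RR^2\hq C,(\RR^2\setminus0)\hq C)$ is the disk bundle of $E$ relative to $E$, and its pullback to $E$ is $(D^2,S^1)\times E$. Proposition \ref{prop: pushout} therefore gives an exact sequence
\begin{equation}\label{final}
H_{j+2}(\Phi)\to H_j(E)\xrightarrow{\partial_j}H_{j+1}(S^1\times Y)\to H_{j+1}(\Phi)\to H_{j-1}(E).
\end{equation}

We compute $\partial_j$. A point $(\theta,b)\in S^1\times E$ stands for the direction $\theta b$, together with the point $b$ in the fiber of $\Phi$. The pullback of $\Phi$ along $e$ has a tautological trivialization, given by the direction itself. It is homotopic to the trivialization coming from $Y$, because $H_1(E)=0$ by Lemma \ref{lem: cancel}. So the attaching map $S^1\times E\to S^1\times Y$ is
\[
(\theta,b)\longmapsto(\theta^{-1},e(\theta b)).
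\]
Hence, up to signs, $\partial_j$ is the map of Lemma \ref{lem: cancel}, under the splitting $H_{j+1}(S^1\times Y)=H_{j+1}(Y)\oplus H_j(Y)$.

By (\ref{final}), $H_i(\Phi)$ is an extension of $\ker\partial_{i-2}$ by $\operatorname{coker}\partial_{i-1}$. Both vanish for $1\leq i\leq5$. The space $\BG_2$ is simply connected \cite{N1}, so it is $5$-connected and $\pi_6=H_6$. The last assertion is now Corollary \ref{cor: variation}(iii).
\end{proof}

Nariman's PL Mather--Thurston theorem \cite{N2} translates this into a statement about groups. It says that the homotopy fiber of $B\PL_c(M)^\delta\to B\PL_c(M)$ has the homology of the space of compactly supported sections of a bundle over $M$ with fiber $\BG_n$. Here the superscript $\delta$ marks the discrete group and the target carries the usual topology.

\begin{corollary}
One has $H_j(G_2)=0$ for $j=1,2,3$, while $H_4(G_2)\cong\pi_6(\BG_2)$ surjects onto $\RR$. For a closed oriented surface $M$, the map $B\PL(M)^\delta\to B\PL(M)$ is an isomorphism on homology in degrees at most $3$. In degree $4$ it is surjective and has a nonzero kernel.
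\end{corollary}

\begin{proof}
By Theorem \ref{thm: codim 2} the spaces of sections are $3$-connected. For $M=\RR^2$ the topological group is contractible and the space of sections is $\Omega^2\BG_2$. The cycles of Theorem \ref{thm: cycle} lie in the kernel in degree $4$, since their bundles are trivial.
\end{proof}

\subsection{Questions for higher codimension}
Proposition \ref{prop: pushout} holds for every $n$. The rest of the proof above uses that the space of directions is a circle. We expect the same cancellation to occur in general.

\begin{conjecture}\label{conj}
For every $n$, the groups $H_j(B\Gamma_n)$ are countable for $j<3n$.
\end{conjecture}

This holds for $n=1$ by \cite{Gr1} and for $n=2$ by Theorem \ref{thm: codim 2}. By Corollary \ref{cor: variation} the range cannot be enlarged for any $n$.

\begin{question}
For $n=2$, the cocycles $\alpha$ and $\beta$ involve only logarithms, whereas $H_3(Y)$ also receives a map from $H_3(\widetilde\GL)$. Does this lead to a state sum built from the dilogarithm, and do products of such state sums detect all of $\pi_6(\BG_2)$?
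\end{question}

\end{document}
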